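\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title[Finite depth and the continuous ring]{Classification of finite depth extensions of von Neumann's continuous ring}
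\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of any characteristic, and let $N$ be the rank completion of $\varinjlim M_{2^n}(k)$. We prove that the finite depth Frobenius extensions of $N$ are classified by their standard invariant, which is a Frobenius algebra in a finite tensor category. We determine which invariants occur and show that each extension is the rank completion of its derived tower. This is the Ocneanu--Popa classification of finite depth subfactors carried over to rings, with no involution, separability or semisimplicity assumed. The standard invariant, together with its dimension function, also classifies amenable extensions of infinite depth. The main tool is a max-flow min-cut theorem for bimodules over $N$.
\end{abstract}
\maketitle

\section{Introduction}

Finite depth came to ring theory from the theory of subfactors. A subfactor of finite index is a Frobenius extension, and every Frobenius extension $M|N$ has a Jones tower and a derived tower of centralizers. Kadison, Nikshych and Szlach\'anyi \cite{KN,KS} used these towers to attach Hopf algebras and Hopf algebroids to extensions of depth two. Kadison \cite{K1} then gave an algebraic definition of finite depth and embedded every finite depth Frobenius extension in one of depth two, with the aim of bringing the Galois theory of \cite{NV} into algebra. A finite depth extension thus has a finite quantum symmetry. One would like to know which symmetries occur, and whether the symmetry determines the extension.

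For subfactors the answer is the theorem of Ocneanu and Popa \cite{O,P1}. A finite depth subfactor of the hyperfinite $\mathrm{II}_1$ factor is determined by its standard invariant and can be rebuilt from its derived tower. Popa \cite{P2} extended this to amenable subfactors; see \cite{HY,T} for the corresponding results on actions of $C^*$-tensor categories. The proofs rest on positivity and Hilbert space estimates, and the invariants they deal with are semisimple.

In algebra, as in analysis, the base has to be chosen well: $\mathbb{Q}$ has many quadratic extensions. The algebraic counterpart of the hyperfinite factor is von Neumann's continuous ring $\cM_k$, the completion of $\varinjlim M_{2^n}(k)$ in the normalized rank metric. Uniqueness theorems for this ring were proved by von Neumann and Halperin \cite{H} and by Ara and Claramunt \cite{AC}; see also \cite{J}. They concern the ring alone. Here we classify its finite depth extensions.

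Let $k$ be algebraically closed and $N=\cM_k$. The \emph{standard invariant} of a Frobenius extension $M|N$ is the tensor category $\cC$ generated by the bimodule $A={}_NM_N$, together with the algebra $A$ in it. The main Theorem~\ref{th-main} says that this invariant gives a bijection, up to isomorphism on the left and equivalence on the right,
$$
\left\{\begin{array}{c}\text{finite depth}\\ \text{Frobenius extensions}\\ \text{of } \cM_k\end{array}\right\}
\longleftrightarrow
\left\{\begin{array}{c}\text{finite tensor categories with a generating}\\ \text{Frobenius algebra whose tensor powers have}\\ \text{finitely many indecomposable summands}\end{array}\right\}.
$$
Every finite tensor category occurs, semisimple or not. Each extension is the rank completion of its derived tower (Theorem~\ref{th-derived}). If $M$ is simple then $M\cong\cM_k$, and the theorem also classifies the simple subrings of finite depth in $\cM_k$ (Corollary~\ref{cor-sub}). Uniqueness holds more generally for amenable extensions (Corollary~\ref{cor-amen}), which may have infinite depth. Existence is proved only for finite categories.

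The overall plan, to approximate locally and then build a generating tunnel, is Popa's. His Hilbert space arguments are replaced by an exact formula for the largest rank in a certain linear family of module maps. That formula is modelled on the shrunk subspace description of noncommutative rank \cite{FR,IQS}, and its proof borrows the idea of augmenting along Wong sequences \cite{IQS} and the ordering used in Ekeland's variational principle \cite{E}.

Section~2 sets up the standard invariant and free actions of tensor categories. Section~3 proves the rank formula. Section~4 uses it to approximate an arbitrary module map by a morphism of $\cC$. In section~5 we deduce that a free action of an amenable category is determined by its dimension function, and in section~6 we construct a free action of every finite tensor category. Section~7 applies these results to Frobenius extensions.

\section{Definition and first properties of the standard invariant}

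Throughout, $k$ is an algebraically closed field, rings are $k$-algebras, bimodules are $k$-central, and $N=\cM_k$. Let $\cV$ be the category of finitely generated projective right $N$-modules. We use the following standard facts and their left-hand versions; see \cite[Chapters 9, 19, 21]{G} and \cite{AC}.
\begin{enumerate}
\item[(N1)] The ring $N$ is simple, regular and self-injective on both sides. It has center $k$ and a unique rank function. All $N$-modules are flat.
\item[(N2)] The category $\cV$ is abelian and its exact sequences split. Its subobjects are the finitely generated submodules. It has an additive dimension function, with $\dim N=1$, which takes every value in $[0,\infty)$. We have $V\cong W$ iff $\dim V=\dim W$. Each Hom space is complete for the rank $\rk f=\dim\im f$.
\item[(N3)] A submodule $U$ of $V\in\cV$ is essential in the smallest subobject $\overline U$ containing it, and $\dim\overline U$ is the supremum of the dimensions of the subobjects inside $U$. Finitely generated nonsingular modules are projective.
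\end{enumerate}
The symbol $\ot$ means $\ot_N$, except that tensoring with a finite dimensional vector space is over $k$. For a bimodule $X$ with $X_N\in\cV$ put $d(X)=\dim X_N$. The number $\dim(V\ot X)$ is a nonnegative additive function of $\dim V$, so
\begin{equation}\label{eq-dim}
\dim(V\ot X)=\dim V\cdot d(X)\qquad(V\in\cV).
\end{equation}

\begin{lemma}\label{lem-sub}
If a bimodule $Y$ is finite projective on both sides, then so are its sub-bimodules and quotient bimodules.
\end{lemma}
\begin{proof}
First, any bimodule $X$ with $X_N\in\cV$ is left nonsingular. Indeed, suppose an essential left ideal kills $x\in X$. By (N3) this ideal contains idempotents $q$ of rank arbitrarily near $1$. Then $xN\subseteq(1-q)X$, which has dimension $(1-\rk q)d(X)$, so $x=0$.

Let $U\subseteq Y$ be a sub-bimodule and $\overline U$ its closure as a right module. Left multiplications are right module maps, so $\overline U$ is a sub-bimodule. The left module $Y/\overline U$ is finitely generated and nonsingular, hence projective. So $\overline U$ is finite projective on the left. Each of the finitely many left generators of $\overline U/U$ is killed by an essential right ideal. Therefore $\overline U/U$ has nonzero right annihilator, and $U=\overline U$ because $N$ is simple.
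\end{proof}

Tensor categories are understood as in \cite{EGNO}: they are $k$-linear, abelian, locally finite and rigid, with $\End\one=k$. The duals have evaluations $X^*\ot X\to\one$ and $X\ot{}^*X\to\one$.

\begin{definition}
A \emph{free action} of a tensor category $\cC$ on $N$ is an exact, fully faithful, $k$-linear monoidal functor $F$ from $\cC$ to $N$-bimodules such that every sub-bimodule of $F(X)$ comes from a subobject of $X$. Two free actions are \emph{conjugate} if there are linear bijections $\theta_X:F_1(X)\to F_2(X)$, natural in $X$, with
$$\theta_{X\ot Y}(x\ot y)=\theta_X(x)\ot\theta_Y(y).$$
\end{definition}

Note that $\theta_\one$ is then an automorphism of $N$. By rigidity each $F(X)$ is finite projective on both sides. The \emph{dimension function} $d(X)=d(F(X))$ is additive on exact sequences, multiplicative, and positive on nonzero objects. If $\cC$ is finite, it must be the Frobenius--Perron dimension, which is at least $1$ on nonzero objects \cite[Section 3.3]{EGNO}. When only one action is in view we omit $F$. For $V,W\in\cV$ we have the transposition isomorphisms
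\begin{align*}
\Hom(V\ot X,W)&\cong\Hom(V,W\ot X^*),\\
\Hom(V,W\ot X)&\cong\Hom(V\ot{}^*X,W).
\end{align*}

An extension $M|N$ is Frobenius when $A={}_NM_N$ is a Frobenius algebra among bimodules. This means that some bimodule map $A\to N$, composed with the multiplication, makes $A$ its own dual. Let $\cC$ be the category of all subquotient bimodules of finite direct sums of the $A^{\ot n}$, $n\ge0$. We call $(\cC,A)$ the \emph{standard invariant} of $M|N$.

\begin{prop}\label{prop-std}
The category $\cC$ is a tensor category, and its inclusion into bimodules is a free action.
\end{prop}
\begin{proof}
By flatness, $\cC$ is closed under $\ot$. Let $X$ be a subquotient of a finite sum $Y$ of powers of $A$. By Lemma~\ref{lem-sub}, $X$ has both duals. They are subquotients of $Y^*\cong Y\cong{}^*Y$, so $\cC$ is rigid. The unit $N$ is simple, with endomorphism ring $k$. If $X\neq0$, then $N$ embeds in $X\ot X^*$, so $d(X)\ge1/d(X^*)\ge1/d(Y)$. Hence $Y$ has finite length. It follows that $\Hom(X,X')\cong\Hom(\one,X'\ot X^*)$ is finite dimensional. Freeness holds by definition.
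\end{proof}

For $Y\neq0$ in a tensor category, let $\langle Y\rangle$ be the category of subquotients of finite sums of copies of $Y$. By Takeuchi's theorem \cite[Section 1.9]{EGNO} it is the category of comodules over a finite dimensional coalgebra. For such a category $\cD$, with simple objects $S_i$ and injective hulls $I_i$ taken in $\cD$, put
$$|\cD|=\sum_i d(S_i^*)\,d(I_i).$$

\begin{definition}
The pair $(\cC,d)$ is \emph{amenable} if for every $X\in\cC$ and $\eps>0$ there is $Y\neq0$ with
$$|\langle Y\oplus(Y\ot X)\rangle|\le(1+\eps)\,|\langle Y\rangle|.$$
A Frobenius extension of $N$ is amenable if its standard invariant is.
\end{definition}

For semisimple categories this is a F\o lner condition of the kind used by Hiai and Izumi \cite{HI}. A finite tensor category is amenable, since we may take $\langle Y\rangle=\cC$.

Following \cite{BDK}, we say that $M|N$ has \emph{finite depth} if, as $N$-bimodules,
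\begin{equation}\label{eq-depth}
A^{\ot(n+1)}\oplus *\cong(A^{\ot n})^q
\end{equation}
for some $n,q\ge1$. This agrees with the Jones tower definition of \cite{K1} whenever $M_N$ is a generator \cite{K2}, as it is over a simple ring. Since $A^{\ot n}$ is a summand of $A^{\ot(n+1)}$ for $n\ge1$, condition \eqref{eq-depth} says that the powers of $A$ have only finitely many indecomposable summands up to isomorphism. In that case $\cC=\langle A^{\ot n}\rangle$ is a finite tensor category.

\begin{example}
Let $\alpha$ be an automorphism of $N$ with no nonzero power inner. Embed $N$ in $M=M_2(N)$ by $x\mapsto\mathrm{diag}(x,\alpha(x))$. This is a Frobenius extension, and $\cC$ is the category of $\mathbb{Z}$-graded vector spaces. It is amenable and has infinite depth.
\end{example}

\section{A max-flow min-cut theorem for free actions}

In this section we fix a free action of a tensor category $\cC$. Freeness is used through the following lemma.

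\begin{lemma}\label{lem-supp}
Let $L,E,W\in\cV$ and $P\in\cC$, and let $K\subseteq L\ot P$ be a subobject in $\cV$.
\begin{enumerate}
\item There is a smallest subobject $\supp K\subseteq P$ with $K\subseteq L\ot\supp K$, and
$$E\ot\supp K=\sum_{b:L\to E}(b\ot1)K.$$
\item Every subobject of $K$ of small enough codimension has the same support as $K$.
\item We have $K\subseteq L'\ot P$ for a subobject $L'\subseteq L$ with $\dim L'\le d({}^*P)\dim K$.
\item Any map $E\ot P\to W$ vanishes on $E'\ot P$ for a subobject $E'\subseteq E$ of codimension at most $d(P^*)\dim W$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sum $P_0=\sum_{b:L\to N}(b\ot1)K$ is a sub-bimodule of $N\ot P=P$, so it is a subobject in $\cC$. It lies in every $P_1$ with $K\subseteq L\ot P_1$. Since $1_L$ is a finite sum of maps factoring through $N$, we have $K\subseteq L\ot P_0$. Composing with the maps $N\to E$ gives the formula in (1).

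Finitely many maps $b$, say $m$ of them, suffice to generate $P_0$. If $K'\subseteq K$ has codimension $\eta$, then $d(P_0/\supp K')\le m\eta$. For small $\eta$ this is less than the dimension of any composition factor of $P_0$, which proves (2). For (3) take the image of the transpose $K\ot{}^*P\to L$. For (4) take the kernel of the transpose $E\to W\ot P^*$.
\end{proof}

Fix $L,E\in\cV$. By a \emph{pencil} we mean a map $\tau:E\ot P\to V$ with $P\in\cC$ and $V\in\cV$. For $a:L\to E$ put
$$\tau[a]=\tau\circ(a\ot1_P):L\ot P\to V,\qquad r_\tau(a)=\rk\tau[a].$$
Note that $|r_\tau(a+b)-r_\tau(a)|\le d(P)\rk b$. An obvious upper bound for $r_\tau$ is
$$m(\tau)=\inf_{P_0\subseteq P}\bigl(\dim L\cdot d(P/P_0)+\dim\tau(E\ot P_0)\bigr).$$

\begin{theorem}\label{th-cut}
For every pencil $\tau$ there is $a:L\to E$ with $r_\tau(a)=m(\tau)$.
\end{theorem}

The proof increases the rank in small steps. Let $c>0$ and let $\cS$ be a finite set of pencils. Say that $a'$ \emph{improves $a$ for $(\tau,c,\cS)$} if
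$$r_\tau(a')-r_\tau(a)\ge c\,\rk(a'-a)\quad\text{and}\quad r_\sigma(a')\ge r_\sigma(a)\ \text{ for all }\sigma\in\cS.$$
This is a partial order on $\Hom(L,E)$. Along a chain, $r_\tau$ is strictly increasing and bounded. So a chain has a cofinal Cauchy sequence, whose limit is an upper bound. By Zorn's lemma, every element of a closed subset of $\Hom(L,E)$ lies below a maximal element of that subset.

Call $\tau$ \emph{critical} at $a$ if
$$\tau\bigl(E\ot\supp\ker\tau[a]\bigr)\subseteq\im\tau[a].$$
In the next two lemmas, $D\ge1$ is any number with $d({}^*P)\le D$.

\begin{lemma}\label{lem-first}
Suppose $\tau$ is not critical at $a$. For every $\cS$ and $\eta>0$ there is $b$ with $0<\rk b<\eta$ such that $a+b$ improves $a$ for $(\tau,1/D,\cS)$.
\end{lemma}
\begin{proof}
Let $K=\ker\tau[a]$ and let $\pi$ be the projection of $V$ onto the cokernel of $\tau[a]$. Call a subobject $K'\subseteq K$ good if $\pi\tau(E\ot\supp K')\ne0$. Then $K$ is good. The support of a sum is the sum of the supports, so when a good subobject is split into two halves, one half is good. This gives a descending chain of good subobjects $K_n$ with $\dim K_n\to0$. As $P$ has finite length, their supports are eventually equal to a fixed $P_1$.

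By Lemma~\ref{lem-supp}(3), choose $L_n\subseteq L$ with $K_n\subseteq L_n\ot P$ and $\dim L_n\to0$. Choose retractions $q_n:L\to L_n$. For each pencil $\sigma:E\ot P_\sigma\to V_\sigma$ in $\cS\cup\{\tau\}$, fix $w_\sigma$ with $\sigma[a]w_\sigma\sigma[a]=\sigma[a]$. By Lemma~\ref{lem-supp}(4) there are subobjects $E_n\subseteq E$, of codimension tending to $0$, such that
\begin{equation}\label{eq-vanish}
(q_n\ot1)\,w_\sigma\,\sigma\ \text{ vanishes on }\ E_n\ot P_\sigma\qquad(\sigma\in\cS\cup\{\tau\}).
\end{equation}
Fix $n$ so large that $\supp K_n=P_1$, $\dim L_n<\eta$ and $\pi\tau(E_n\ot P_1)\ne0$. By Lemma~\ref{lem-supp}(1) there is $b_1:L_n\to E_n$ such that $\pi\tau(b_1\ot1)$ is nonzero on $K_n$. It is injective on some nonzero subobject $K'\subseteq K_n$. Choose $L'\subseteq L_n$ with $K'\subseteq L'\ot P$ and $\dim L'\le D\dim K'$, and an idempotent $q'$ of $L_n$ with image $L'$. Put $b=b_1q'q_n$. Then $0<\rk b<\eta$ and $\rk b\le D\dim K'$, and $\pi\tau[b]$ is injective on $K'$.

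Write $u=\sigma[a]$, $\beta=\sigma[b]$ and $w=w_\sigma$. By \eqref{eq-vanish} we have $\beta w\beta=0$. Hence $1-w\beta$ is invertible, and
$$(u+\beta)(1-w\beta)=u+(1-uw)\beta.$$
Since $uw$ is a projection onto $\im u$, the kernel of the right side is $\ker u\cap\beta^{-1}(\im u)$. So $\rk(u+\beta)\ge\rk u$ for every $\sigma$. For $\sigma=\tau$ the rank increases by at least $\dim K'\ge\rk b/D$.
\end{proof}

\begin{lemma}\label{lem-step}
Suppose $P$ has length at most $\ell$ and $r_\tau(a)<m(\tau)$. Put $c=2^{-\ell}/D$. For every $\cS$ and $\eta>0$ there is $b$ with $0<\rk b<\eta$ such that $a+b$ improves $a$ for $(\tau,c,\cS)$.
\end{lemma}
\begin{proof}
We use induction on $\ell$; the case $\ell=0$ is vacuous. By Lemma~\ref{lem-first} we may assume that $\tau$ is critical at $a$. Put
$$K=\ker\tau[a],\qquad P_0=\supp K,\qquad W=\tau(E\ot P_0)\subseteq\im\tau[a].$$
We have $P_0\ne0$, for otherwise $r_\tau(a)=\dim L\cdot d(P)\ge m(\tau)$. Let $\bar\tau:E\ot(P/P_0)\to V/W$ be the induced pencil. For any $a'$,
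\begin{equation}\label{eq-quot}
W\subseteq\im\tau[a']\ \Longrightarrow\ r_\tau(a')=r_{\bar\tau}(a')+\dim W.
\end{equation}
Using the subobjects of $P$ that contain $P_0$, we see that $m(\tau)\le m(\bar\tau)+\dim W$. Hence $r_{\bar\tau}(a)<m(\bar\tau)$.

The kernel of $\tau[a']$ meets $K$ in codimension at most $d(P)\rk(a'-a)$. By Lemma~\ref{lem-supp}(2) we may therefore decrease $\eta$ so that
\begin{equation}\label{eq-robust}
\rk(a'-a)<\eta\ \Longrightarrow\ P_0\subseteq\supp\ker\tau[a'].
\end{equation}
Since $d({}^*(P/P_0))\le D$, induction gives $a_1$ improving $a$ for $(\bar\tau,2c,\cS\cup\{\tau\})$, with $\rho=\rk(a_1-a)$ in $(0,\eta/2)$. Now use the order given by $(\tau,1/D,\cS\cup\{\bar\tau\})$. In the closed ball of radius $\rho$ about $a_1$, choose a maximal element $a_2$ above $a_1$. We claim that
$$r_\tau(a_2)\ge r_\tau(a)+2c\rho.$$
If $\rk(a_2-a_1)=\rho$, this holds because $2c\le1/D$. Otherwise Lemma~\ref{lem-first} and maximality show that $\tau$ is critical at $a_2$. Then $W\subseteq\im\tau[a_2]$ by \eqref{eq-robust}. Applying \eqref{eq-quot} at $a_2$ and at $a$,
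$$r_\tau(a_2)\ge r_{\bar\tau}(a_1)+\dim W\ge r_{\bar\tau}(a)+2c\rho+\dim W=r_\tau(a)+2c\rho.$$
This proves the claim. As $\rk(a_2-a)\le2\rho<\eta$, the map $b=a_2-a$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-cut}]
Take $c$ as in Lemma~\ref{lem-step}, and take $a$ maximal for $(\tau,c,\emptyset)$.
\end{proof}

\section{Local approximation by morphisms of the category}

We first put the density of matrix algebras in $N$ into a convenient form.

\begin{lemma}\label{lem-matrix}
Let $E_1,\ldots,E_m\in\cV$, let finitely many maps $\varphi:E_j\to E_i$ among them be given, and let $\delta>0$. There are a nonzero $E\in\cV$, finite dimensional vector spaces $U_i$, and maps $\iota_i:U_i\ot E\to E_i$ with kernels and cokernels of dimension at most $2\delta$, such that each $\varphi$ has a linear map $\varphi^0:U_j\to U_i$ with
$$\rk\bigl(\varphi\iota_j-\iota_i(\varphi^0\ot1)\bigr)\le2\delta.$$
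\end{lemma}
\begin{proof}
Realize $E_i$ as the image of an idempotent $p_i\in\End N^s$, and extend each $\varphi$ so that $\varphi=p_i\varphi p_j$. Approximate these maps within $\delta$ by matrices $\tilde p_i,\tilde\varphi$ over one subalgebra $M_{2^n}(k)\subseteq N$. Put $E=e_{11}N$. Then $N^s=k^{s2^n}\ot E$, and $\tilde p_i,\tilde\varphi$ act on the first factor. Let $U_i$ be the image of $\tilde p_i$ in $k^{s2^n}$. Let $\iota_i$ be the restriction of $p_i$, and let $\varphi^0$ be the restriction of $\tilde p_i\tilde\varphi$. The estimates follow from
$$\rk p_i\tilde p_i\ge\rk p_i-\delta,\qquad \rk\tilde p_i\le\rk p_i+\delta,\qquad \rk(\varphi-p_i\tilde p_i\tilde\varphi)\le2\delta.\qedhere$$
\end{proof}

A \emph{partial morphism} $\gamma=(Z,g)$ from $X$ to $Y$ in $\cC$ consists of a subobject $Z\subseteq X$ and a morphism $g:Z\to Y$. Its distance from a map $f:L\ot X\to L\ot Y$ in $\cV$ is
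$$\Delta(f,\gamma)=\dim L\cdot d(X/Z)+\rk\bigl(f|_{L\ot Z}-1_L\ot g\bigr).$$

\begin{theorem}\label{th-local}
Let $\cC$ act freely on $N$, with $(\cC,d)$ amenable. Let $0\ne V\in\cV$, let $f:V\ot X\to V\ot Y$ be a map in $\cV$, and let $\eps>0$. There are $P\in\cC$, $L\in\cV$, an isomorphism $u:L\ot P\to V$ and a partial morphism $\gamma$ from $P\ot X$ to $P\ot Y$ with
$$\Delta\bigl((u\ot1_Y)^{-1}f(u\ot1_X),\,\gamma\bigr)<\eps.$$
\end{theorem}
\begin{proof}
We may assume $Y=\one$. Indeed, suppose $(Z,g)$ approximates the transpose $V\ot X\ot{}^*Y\to V$ of $f$. Let $\kappa:P\ot X\to P\ot X\ot{}^*Y\ot Y$ be the coevaluation. Then $(\kappa^{-1}(Z\ot Y),(g\ot1)\kappa)$ approximates $f$, with the error multiplied by at most $d(Y)$.

Put $\eps'=\eps/(2\dim V)$. By amenability there are $\cD=\langle Y_0\rangle$ and $\cD^+=\langle Y_0\oplus(Y_0\ot X)\rangle$ with $|\cD^+|\le(1+\eps')|\cD|$. Let $S_i$ be the simple objects of $\cD^+$, and $I_i^+$ their injective hulls in $\cD^+$. Let $I_i$ be the largest subobject of $I_i^+$ lying in $\cD$. It is the injective hull of $S_i$ in $\cD$ if $S_i\in\cD$, and is zero otherwise.

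\emph{Coordinates.} Put $E_i=V\ot S_i^*$. Since sequences in $\cV$ split, the evaluation $E_i\ot S_i\to V$ extends to a map $\tau_i:E_i\ot I_i^+\to V$. For $T\in\cD^+$ define
\begin{equation}\label{eq-coord}
\Theta_T:\ \bigoplus_i\Hom(T,I_i^+)\ot E_i\longrightarrow V\ot T^*
\end{equation}
to be the transpose of $\tau_i(1\ot h)$ on $h\ot E_i$. This is a natural transformation between exact functors of $T$, and it is the identity for $T=S_j$. So it is always an isomorphism. Consequently, for $W\in\cV$, every map $W\ot T\to V$ has the form $\sum_{i,h}\tau_i(\varphi_h\ot h)$. Here $h$ runs over a basis of $\Hom(T,I_i^+)$ and $\varphi_h:W\to E_i$.

Apply this to $f(\tau_j\ot1_X)$ restricted to $E_j\ot(I_j\ot X)$, for each $j$. We obtain finitely many maps $\varphi_h:E_j\to E_i$, indexed by morphisms $h:I_j\ot X\to I_i^+$. Apply Lemma~\ref{lem-matrix} to them. Below, the constants in $O(\delta)$ depend only on the choices made before that lemma was applied. Define
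$$P=\bigoplus_iU_i\ot I_i\ \subseteq\ P^+=\bigoplus_iU_i\ot I_i^+,\qquad g=\sum_h\varphi_h^0\ot h:\ P\ot X\to P^+.$$
Let $\tau^+=\sum_i\tau_i(\iota_i\ot1):E\ot P^+\to V$, and let $\tau$ be its restriction to $E\ot P$. By construction,
\begin{equation}\label{eq-inter}
\rk\bigl(f(\tau\ot1_X)-\tau^+(1_E\ot g)\bigr)=O(\delta).
\end{equation}
Since $\dim E\cdot\dim_kU_i=\dim V\cdot d(S_i^*)+O(\delta)$, we also have
\begin{equation}\label{eq-size}
\begin{aligned}
\dim E\cdot d(P)&=|\cD|\dim V+O(\delta),\\
\dim E\cdot d(P^+)&=|\cD^+|\dim V+O(\delta).
\end{aligned}
\end{equation}
In particular $P\ne0$ for small $\delta$. Choose $L$ with $\dim L\cdot d(P)=\dim V$.

\emph{The cuts of $\tau$.} Let $P_0\subseteq P$ and $V_0=\tau(E\ot P_0)$. For $S_i\in\cD$, let $Q_i$ be its projective cover in $\cD$. Composing $\Theta_{Q_i}$ with the maps $\iota_j$ gives a map
$$\Hom(Q_i,P)\ot E\longrightarrow V\ot Q_i^*$$
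with kernel of dimension $O(\delta)$. On $p\ot E$ it is the transpose of $\tau(1\ot p)$, so it carries $\Hom(Q_i,P_0)\ot E$ into $V_0\ot Q_i^*$. Hence
$$\dim E\cdot[P_0:S_i]\le\dim V_0\cdot d(Q_i^*)+O(\delta).$$
Now $[Q_i:S_j]=\dim_k\Hom(Q_i,I_j)=[I_j:S_i]$, so that $\sum_id(S_i)d(Q_i^*)=|\cD|$. Multiplying the last inequality by $d(S_i)$ and summing gives
$$\dim E\cdot d(P_0)\le|\cD|\dim V_0+O(\delta).$$
By \eqref{eq-size} this yields $\dim V_0\ge\dim L\cdot d(P_0)-O(\delta)$, uniformly in $P_0$. Therefore $m(\tau)\ge\dim V-O(\delta)$.

\emph{The isomorphism.} By Theorem~\ref{th-cut} there is $a:L\to E$ with $\rk\tau[a]\ge\dim V-O(\delta)$. Since $\dim(L\ot P)=\dim V$, the kernel and cokernel of $\tau[a]$ are isomorphic. So there is an isomorphism $u:L\ot P\to V$ with $\rk(u-\tau[a])=O(\delta)$.

Let $Z=g^{-1}(P)$. By \eqref{eq-size},
$$\dim L\cdot d((P\ot X)/Z)\le\dim L\cdot d(P^+/P)\le\eps'\dim V+O(\delta).$$
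Composing the map in \eqref{eq-inter} with $a\ot1_Z$ shows that $f(u\ot1)-u(1\ot g)$ has rank $O(\delta)$ on $L\ot Z$. Thus $\gamma=(Z,g|_Z)$ works for small $\delta$.
\end{proof}

\section{A uniqueness theorem for amenable actions}

A \emph{tunnel} for a free action consists of nonzero objects $P_1,P_2,\ldots$ of $\cC$, modules $L_0=N,L_1,L_2,\ldots$ in $\cV$, and isomorphisms $L_n\ot P_n\to L_{n-1}$. Put $R_n=P_n\ot\cdots\ot P_1$. The tunnel identifies $N$ with $L_n\ot R_n$, so $\dim L_n=1/d(R_n)$.

An element $x$ of $F(X)=\Hom(N,N\ot X)$ then becomes a map $L_n\ot R_n\to L_n\ot R_n\ot X$. So $\Delta(x,\gamma)$ is defined for every partial morphism $\gamma$ from $R_n$ to $R_n\ot X$. It does not change when $\gamma$ is replaced by $P_{n+1}\ot\gamma$, so any two partial morphisms can be brought to the same level $n$. Call $x$ \emph{approximable} if $\inf_\gamma\Delta(x,\gamma)=0$, the infimum being over all levels.

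For $\gamma=(Z,g)$ and $\gamma'=(Z',g')$ of level $n$, define linear combinations on $Z\cap Z'$. For $h:X\to Y$ put $h\gamma=(Z,(1\ot h)g)$. If $\gamma'$ has target $R_n\ot Y$, let $\gamma\gamma'$ be $(g\ot1_Y)g'$ with domain $g'^{-1}(Z\ot Y)$. The element $x\ot y$ corresponds to the map $(x\ot1_Y)y$. Subadditivity of rank and codimension gives, for $\lambda\in k$,
\begin{equation}\label{eq-rules}
\begin{aligned}
\Delta(x+\lambda x',\gamma+\lambda\gamma')&\le\Delta(x,\gamma)+\Delta(x',\gamma'),\\
\Delta(F(h)x,h\gamma)&\le\Delta(x,\gamma),\\
\Delta(x\ot y,\gamma\gamma')&\le d(Y)\Delta(x,\gamma)+\Delta(y,\gamma'),\\
\Delta(x',\gamma)&\le\Delta(x,\gamma)+\rk(x-x'),
\end{aligned}
\end{equation}
and also
\begin{equation}\label{eq-rank}
\bigl|\rk x-d(\im g)/d(R_n)\bigr|\le\Delta(x,\gamma).
\end{equation}

We say that $\cC$ is \emph{countably generated} if there are objects $Y_1,Y_2,\ldots$ such that every object is a subquotient of a finite direct sum of them. Standard invariants have this property.

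\begin{theorem}\label{th-unique}
Let $F_1,F_2$ be free actions on $N$ of a countably generated tensor category $\cC$, with the same dimension function $d$. If $(\cC,d)$ is amenable, then $F_1$ and $F_2$ are conjugate.
\end{theorem}
\begin{proof}
We construct tunnels for the two actions with the same objects $P_n$. Each $F_s(Y_m)$ has a countable subset spanning a dense subspace. Enumerate the tasks of approximating one of these elements within $1/j$, for $j\ge1$. Suppose both tunnels are built up to level $n$, and the next task concerns $x\in F_s(Y_m)$. Theorem~\ref{th-local}, applied to
$$x:L_n\ot R_n\to L_n\ot R_n\ot Y_m,$$
supplies $P_{n+1}$ and a step in the tunnel for $F_s$ which accomplishes the task. For the other action take any module of dimension $\dim L_n/d(P_{n+1})$ and any isomorphism given by (N2).

By \eqref{eq-rules}, the approximable elements form closed subspaces, preserved by morphisms of $\cC$. So all elements of $F_s(X)$ are approximable when $X$ is a quotient of a finite sum of the $Y_m$. The property also passes to subobjects. Indeed, let $X\subseteq Y$ and $x\in F_s(X)$, and let $(Z,g)$ approximate $x$ in $F_s(Y)$. Replacing $Z$ by $g^{-1}(R_n\ot X)$ at most doubles $\Delta$, because $x$ vanishes in $F_s(Y/X)$. Hence every element is approximable, for both actions.

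Write $\Delta_s$ for the distance in the action $F_s$. Let $\Gamma_X$ be the set of pairs $(x_1,x_2)\in F_1(X)\oplus F_2(X)$ with
$$\inf_\gamma\,\bigl(\Delta_1(x_1,\gamma)+\Delta_2(x_2,\gamma)\bigr)=0.$$
By \eqref{eq-rules}, the $\Gamma_X$ are subspaces, preserved by morphisms and by tensor products. By \eqref{eq-rank}, $\rk x_1=\rk x_2$ on $\Gamma_X$. So $\Gamma_X$ is the graph of an injective linear map $\theta_X$ defined on a subspace of $F_1(X)$.

Given $x_1\in F_1(X)$, choose $\gamma_j=(Z_j,g_j)$ with $\delta_j=\Delta_1(x_1,\gamma_j)\to0$. Since sequences in $\cV$ split, $1\ot g_j$ extends to an element $y_j\in F_2(X)$, and $\Delta_2(y_j,\gamma_j)\le\delta_j$. Applying \eqref{eq-rank} to $\gamma_i-\gamma_j$ in both actions gives $\rk(y_i-y_j)\le2(\delta_i+\delta_j)$. The limit $x_2$ of the $y_j$ satisfies $(x_1,x_2)\in\Gamma_X$. Thus $\theta_X$ is defined everywhere, and by symmetry it is onto.
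\end{proof}

\begin{cor}\label{cor-amen}
Two amenable Frobenius extensions $M|N$ and $M'|N$ are isomorphic if and only if there is a dimension preserving tensor equivalence $\cC\to\cC'$ carrying $A$ to an algebra isomorphic to $A'$.
\end{cor}

An isomorphism of extensions means an algebra isomorphism $M\to M'$ carrying $N$ onto $N$.

\begin{proof}
An isomorphism induces such an equivalence, because the rank function of $N$ is unique. Conversely, an equivalence gives two free actions of $\cC$ with $F_1(A)=M$ and $F_2(A)\cong M'$. By Theorem~\ref{th-unique} they are conjugate. Naturality with respect to $A\ot A\to A$ and $\one\to A$ shows that $\theta_A$ is a ring isomorphism extending $\theta_\one$.
\end{proof}

\section{Existence of free actions of finite tensor categories}

In this section $\cC$ is a finite tensor category and $d$ is its Frobenius--Perron dimension. Recall from \cite{EGNO} that projective objects of $\cC$ are injective and form a tensor ideal. Fix a projective generator $Q$ in which every indecomposable projective occurs at least twice, and put $R_n=Q^{\ot n}$. For $Y\ne0$ the object $Q\ot Y$ is again a projective generator, since $\Hom(Q\ot Y,S)\cong\Hom(Q,S\ot Y^*)\ne0$ for every simple $S$.

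We use the following theorem of Ara and Claramunt \cite{AC}: the completion of an ultramatricial $k$-algebra for a non-discrete extremal rank function is isomorphic to $\cM_k$. Recall also that a finite left $\cC$-module category $\cE$ is \emph{exact} if $Q\ot Y$ is projective for all $Y\in\cE$. An example is $\cC$ itself.

\begin{lemma}\label{lem-af}
Let $\cE$ be an indecomposable exact module category and $0\neq Y_0\in\cE$. The algebra $\varinjlim\End(R_n\ot Y_0)$, formed with the maps $f\mapsto1_Q\ot f$, is ultramatricial. It has a unique rank function, and its completion is $\cM_k$.
\end{lemma}
\begin{proof}
Let $S_j$ be the simple objects of $\cE$ and $Q_j$ their projective covers. Choose sections $s_j$ of the epimorphisms $Q\ot Q_j\to Q\ot S_j$. The maps $(1\ot h)s_j$, for $h:Q_j\to Y$, define a natural transformation
$$\bigoplus_j\Hom(Q_j,Y)\ot(Q\ot S_j)\longrightarrow Q\ot Y.$$
Both sides are exact in $Y$, and the map is invertible on simple objects. So it is an isomorphism. Hence $\End Y\to\End(Q\ot Y)$ factors through $\prod_j\End_k\Hom(Q_j,Y)$.

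Our algebra is thus a limit of such products, with constant inclusion matrix $([Q\ot S_j:S_i])$. By indecomposability, $S_i$ is a subquotient of $X\ot S_j$ for some $X\in\cC$ \cite[Section 7.6]{EGNO}. By the choice of $Q$, all entries of the matrix are therefore at least $2$. The Perron--Frobenius theorem shows that there is exactly one pseudo-rank function, and that it is a rank function. It is non-discrete because all block sizes tend to infinity. The theorem of \cite{AC} applies.
\end{proof}

\begin{theorem}\label{th-exist}
Every finite tensor category has a free action on $N$, and this action is unique up to conjugacy.
\end{theorem}
\begin{proof}
Uniqueness is a case of Theorem~\ref{th-unique}.

\emph{Construction.} Let $\cC_\infty$ be the direct limit of $\cC\to\cC\to\cdots$ under the functor $Q\ot-$. Write $(n,Y)$ for the object $Y$ of the $n$-th copy, so that $(n,Y)\cong(n+1,Q\ot Y)$. This is an abelian category, on which $\cC$ acts from the right by $(n,Y)\ot X=(n,Y\ot X)$. Its exact sequences split, and every object is a summand of a multiple of $(0,\one)$. So $\cC_\infty$ is the category of finite projective right modules over $B=\varinjlim\End R_n$. The action of $\cC$ is given by an exact monoidal functor into $B$-bimodules,
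$$F_0(X)=\varinjlim\Hom(R_n,R_n\ot X).$$

The additive function $\dim(n,Y)=d(Y)/d(Q)^n$ gives a rank function on $B$. By Lemma~\ref{lem-af} we may identify the completion of $B$ with $N$. Put $F(X)=F_0(X)\ot_BN$. The left action $B\to\End F(X)_N$ multiplies ranks by $d(X)$, so it extends to $N$ by continuity. The maps $F(h)$ and the isomorphisms
$$F(X)\ot_NF(Y)\cong F_0(X)\ot_BF(Y)\cong F(X\ot Y)$$
are left $B$-linear, hence left $N$-linear by continuity. So $F$ is an exact faithful monoidal functor into $N$-bimodules. With $L_n=(n,\one)\ot_BN$ we have $F(X)=L_n\ot R_n\ot X$. The union of the algebras $\End(R_n\ot X)$ is dense in $\End F(X)_N$.

\emph{Sub-bimodules.} Let $U\subseteq F(X)$ be a sub-bimodule. By Lemma~\ref{lem-sub} it is the image of an idempotent of $F(X)_N$. Use the metric
$$\dist(U,U')=\dim(U+U')-\dim(U\cap U')$$
on subobjects, and identify $Z\subseteq R_n\ot X$ with $L_n\ot Z$. Fix $\delta$ with $0<6\delta<d(Q)^{-3}$. Approximating the idempotent gives $n\ge1$ and $Z\subseteq R_n\ot X$ with $\dist(U,Z)<\delta$.

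For $a\in\End R_n$, let $\varphi_a:Z\to(R_n\ot X)/Z$ be induced by $a\ot1$. Since $U$ is stable under $a\ot1$, the map $1_{L_n}\ot\varphi_a$ has rank less than $\delta$. As $k$ is infinite, we can choose $a_0$ so that the linear map $\Hom(Q,\varphi_{a_0})$ has maximal rank. Then
$$\varphi_a(\ker\varphi_{a_0})\subseteq\im\varphi_{a_0}\qquad\text{for all }a,$$
for otherwise a generic $a_0+\lambda a$ would give larger rank. (This observation goes back to Flanders \cite{Fl}.) So $Z'=\sum_a(a\ot1)\ker\varphi_{a_0}$ lies between $\ker\varphi_{a_0}$ and the preimage of $\im\varphi_{a_0}$ in $R_n\ot X$. The same is true of $Z$. Hence $Z'$ is stable under $\End R_n$, and $\dist(U,Z')<3\delta$.

For projective $Y$ put $G(Y)=\sum_{h:R_n\to Y}(h\ot1)Z'$. This is an additive subfunctor of $Y\mapsto Y\ot X$, and $G(R_n)=Z'$. The same construction at level $n+1$, starting from $Q\ot Z$, gives a subfunctor $G'$ with $\dist(U,G'(R_{n+1}))<3\delta$. Thus
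\begin{equation}\label{eq-close}
\dist\bigl(G'(Q\ot R_n),\,Q\ot G(R_n)\bigr)<6\delta.
\end{equation}
Let $\pi:Q_1\to\one$ be a projective cover. The multiplicity of $Q_1$ as a summand of $R_n$ is
$$\dim_k\Hom(R_n,\one)=\dim_k\Hom(Q,R_{n-1}^*)\ge\mathrm{length}(R_{n-1})\ge d(Q)^{n-2}.$$
Nonzero objects have $d\ge1$. So if $G'(Q\ot Q_1)$ and $Q\ot G(Q_1)$ were different, additivity would make the distance in \eqref{eq-close} at least $d(Q)^{n-2}/d(Q)^{n+1}$. This contradicts the choice of $\delta$, so they are equal.

Put $X_0=(\pi\ot1)G(Q_1)\subseteq X$. The epimorphism $1\ot\pi:Q\ot Q_1\to Q$ splits, so
$$G'(Q)=(1\ot\pi\ot1)\,G'(Q\ot Q_1)=Q\ot X_0.$$
By additivity $G'(R_{n+1})=R_{n+1}\ot X_0$, that is, $\dist(U,F(X_0))<3\delta$. Distinct subobjects of $X$ have images at distance at least $1$. So $X_0$ does not depend on $\delta$, and $U=F(X_0)$.

Finally, the graph of a bimodule map $F(X)\to F(Y)$ comes from a subobject of $X\oplus Y$. That subobject projects isomorphically onto $X$, because $F$ is exact and faithful. Hence $F$ is full.
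\end{proof}

\section{Application to finite depth Frobenius extensions}

An algebra $A$ \emph{generates} $\cC$ if every object is a subquotient of a finite sum of powers of $A$. Two pairs $(\cC,A)$ and $(\cC',A')$ are \emph{equivalent} if some tensor equivalence carries $A$ to an algebra isomorphic to $A'$.

\begin{theorem}\label{th-main}
Let $k$ be an algebraically closed field and $N=\cM_k$. The standard invariant gives a bijection between
\begin{enumerate}
\item isomorphism classes of finite depth Frobenius extensions $M|N$;
\item equivalence classes of pairs $(\cC,A)$, where $\cC$ is a finite tensor category and $A$ is a nonzero Frobenius algebra which generates $\cC$ and whose tensor powers have finitely many indecomposable summands up to isomorphism.
\end{enumerate}
\end{theorem}
\begin{proof}
The map is well defined by section~2. A finite tensor category is amenable and has only one dimension function, so the map is injective by Corollary~\ref{cor-amen}. Given $(\cC,A)$, let $F$ be the action of Theorem~\ref{th-exist}. Then $M=F(A)$ is a Frobenius extension of $N$ satisfying \eqref{eq-depth}. Since $F$ is free and $A$ generates, its standard invariant is $(\cC,A)$.
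\end{proof}

By freeness, the intermediate rings of $M|N$ are exactly the subalgebras of $A$ in $\cC$.

\begin{example}
Let $\cC$ be any finite tensor category, and let $X$ be the sum of its indecomposable projectives, each taken once. Then $X^{**}\cong X$, so $A=X\ot X^*$ is a Frobenius algebra. It is a projective generator, so the pair $(\cC,A)$ is as in (2). The ring $M=\End F(X)_N$ is simple. Thus the representations of a Taft algebra, or the modular representations of a finite group, form the standard invariant of a finite depth extension of simple rings.
\end{example}

We next recover the extension from its centralizers. Put
$$C_m=\End{}_N(M^{\ot m})_N,\qquad D_m=\End{}_N(M^{\ot(m+1)})_M.$$
In the notation of \cite[Section 8]{K1}, these are the terms $M_{2m-1}^N$ and $M_{2m}^N$ of the derived tower. They are finite dimensional. Embed $C_m$ in $D_m$ by $f\mapsto f\ot1$, and pass from $m$ to $m+1$ by $f\mapsto1\ot f$. Give $f\in D_m$ the rank $d(\im f)/d(A)^{m+1}$.

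For any $R\in\cC$, a morphism $x:R\to R\ot A$ extends uniquely to a right $A$-module endomorphism $\tilde x$ of $R\ot A$, and
\begin{equation}\label{eq-metric}
d(\im x)\le d(\im\tilde x)\le d(A)\,d(\im x).
\end{equation}
The composition of these endomorphisms corresponds to the product induced by the multiplication of $A$.

\begin{theorem}\label{th-derived}
A finite depth Frobenius extension $N\subseteq M$ is isomorphic to the rank completion of $\bigcup_mC_m\subseteq\bigcup_mD_m$.
\end{theorem}
\begin{proof}
It suffices to show that in Theorem~\ref{th-local} we may take $P$ to be a power of $A$ and $\gamma$ to be defined everywhere. Indeed, the procedure of section~5 then gives a tunnel in which each $R_n$ is a power of $A$, the algebras $\End R_n$ have dense union in $N$, and the algebras $\Hom(R_n,R_n\ot A)$ have dense union in $M$. The theorem then follows from \eqref{eq-metric}.

A projective subquotient of an object of $\cC$ is a summand of it. So some power $T$ of $A$ has the form $Q'\oplus T'$, with $Q'$ a projective generator. The object $T^{\ot j}$ is the sum of a projective and $T'^{\ot j}$, and $(d(T')/d(T))^j\to0$. Also, $T\ot-$ acts on the classes of indecomposable projectives by a matrix with positive entries. By the Perron--Frobenius theorem, the multiplicities of these projectives in $T^{\ot m}\ot P$, divided by $d(T^{\ot m}\ot P)$, converge as $m\to\infty$. The limits do not depend on $P\neq0$, and they account for the whole dimension.

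Take $P,L,u,\gamma$ from Theorem~\ref{th-local}. A further tunnel step replaces $P$ by $P'\ot P$, for any nonzero $P'$, and leaves $\Delta$ unchanged. So we may assume that $P$ is projective. Then $P\ot Y$ is injective, and $\gamma$ extends to all of $P\ot X$ without increasing $\Delta$.

Given $\eta>0$, choose $m$ large, then $m'$ much larger, and let $s$ be the integer part of $d(T^{\ot m'})/d(T^{\ot m}\ot P)$. By the convergence just noted, the objects
$$P_1=(T^{\ot m})^{\oplus s}\ot P,\qquad P_2=T^{\ot m'}$$
have a common summand $H$ with $d(H)\ge(1-\eta)d(P_i)$ for $i=1,2$. A tunnel step gives $V\cong L_1\ot P_1$ and a morphism $g_1:P_1\ot X\to P_1\ot Y$ approximating $f$ within $\eps$.

Choose $L_2$ with $\dim L_2\cdot d(P_2)=\dim V$. The smaller of $L_1,L_2$, call it $L'$, is a summand of both. So $L'\ot H$ is a summand of both $L_i\ot P_i$, with complements of equal dimension at most $\eta\dim V$. Identify these complements. This gives $V\cong L_2\ot P_2$. Let $g_2:P_2\ot X\to P_2\ot Y$ be the component $H\ot X\to H\ot Y$ of $g_1$, extended by zero. The maps $1\ot g_1$ and $1\ot g_2$ have the same component from $L'\ot H\ot X$ to $L'\ot H\ot Y$. So they differ in rank by at most $\eta(d(X)+d(Y))\dim V$, which is as small as we please.
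\end{proof}

Subfactor theory usually fixes the larger ring. For simple rings this makes no difference.

\begin{cor}\label{cor-sub}
Let $M|N'$ be a finite depth Frobenius extension of simple algebras. Then $N'\cong\cM_k$ if and only if $M\cong\cM_k$. Hence Theorem~\ref{th-main}, restricted to simple algebras $A$, classifies up to automorphisms of $\cM_k$ the simple subalgebras over which $\cM_k$ is a Frobenius extension of finite depth.
\end{cor}
\begin{proof}
Suppose $N'=N$. By Theorem~\ref{th-main} we may assume $M=F(A)$ for the action constructed in section~6. By freeness, $M$ is simple exactly when $A$ is. Coulembier, Stroi\'nski and Zorman \cite[Theorem 7.1]{CSZ} proved that an algebra in a finite tensor category is exact iff it is a finite product of simple algebras. So the right $A$-modules in $\cC$ form an indecomposable exact module category. By \eqref{eq-metric}, $M$ is the rank completion of $\varinjlim\End_A(R_n\ot A)$. This is $\cM_k$ by Lemma~\ref{lem-af}.

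Now suppose $M\cong\cM_k$. The ring $M_1=\End M_{N'}\cong M\ot_{N'}M$ is Morita equivalent to $N'$, hence simple, and is a Frobenius extension of $M$. Tensoring \eqref{eq-depth} with $M$ on both sides shows that $M_1|M$ has finite depth. So $M_1\cong\cM_k$ by the first part, and $N'$ is a corner of a matrix ring over $\cM_k$. Matrix rings over $\cM_k$ and nonzero corners of $\cM_k$ are isomorphic to $\cM_k$ \cite[Section 2]{AC}.
\end{proof}

The proof of Theorem~\ref{th-exist} uses the finiteness of $\cC$ in an essential way, while that of Theorem~\ref{th-unique} does not. This leaves one gap between the amenable and the finite depth classifications.

Question: does every countably generated tensor category with an amenable dimension function $d$ act freely on $\cM_k$ with dimension function $d$?

\end{document}
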